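\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tp}{top}

\begin{document}

\title[Almost fixed points in weakly modular graphs]{Almost Fixed Points in Weakly Modular Graphs\\ and the Conjugacy Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weakly modular graphs were put forward by Chalopin, Chepoi, Hirai, and Osajda as a common framework for combinatorial nonpositive curvature. The classical algebraic consequences of nonpositive curvature have so far been obtained for subclasses that carry a bicombing. We establish several of them for the whole class. For every group acting geometrically on a weakly modular graph we show that:
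\begin{itemize}
\item the conjugacy problem is solvable, and centralizers of elements are of type $FP_\infty$;
\item torsion elements form finitely many conjugacy classes, and the translation lengths of the other elements are bounded away from zero;
\item finitely generated abelian subgroups are undistorted, and torsion-free solvable subgroups are virtually abelian.
\end{itemize}
These results come from a theorem about nonexpansive self-maps of weakly modular graphs of bounded degree. The minimal displacement of such a map equals its translation length up to a constant depending only on the degree, and the sublevel sets of the displacement function are coarsely acyclic. No bicombing is constructed. Its role is played by the Lefschetz trace formula.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Avant-propos}
A connected graph $G$ with distance function $d$ is \emph{weakly modular} \cite{Che} if, for every vertex $u$ and every $k\ge 2$, two vertices $v,w$ at distance $k$ from $u$ have a common neighbor at distance $k-1$ from $u$ in each of the following situations:
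\begin{itemize}
\item \emph{Triangle condition} (TC): $v$ and $w$ are adjacent.
\item \emph{Quadrangle condition} (QC): $d(v,w)=2$, and $v,w$ have a common neighbor at distance $k+1$ from $u$.
\end{itemize}
A group is called \emph{weakly modular} if it acts geometrically on such a graph. This article asks how much of the theory of nonpositively curved groups follows from (TC) and (QC) alone.

\subsection{Motivation}

\subsubsection*{Geometric group theory}
Chalopin, Chepoi, Hirai, and Osajda \cite{CCHO} proved two results that apply to all weakly modular groups: a local-to-global characterization of the underlying graphs and a quadratic isoperimetric inequality. The latter solves the word problem. It is not sufficient for finer conclusions, since a group with quadratic Dehn function may have an unsolvable conjugacy problem \cite{OS} or contain the Baumslag--Solitar group $BS(1,2)$ \cite{CT}.

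Finer conclusions were reached one subclass at a time. Biautomaticity was proved for groups acting geometrically on median graphs \cite{NR}, bridged graphs \cite{JS}, swm-graphs \cite[Section 6.9]{CCHO}, Helly graphs \cite{CCGHO}, and graphs with convex balls \cite{CCG}. The theory of Gersten and Short \cite{GS} then controls conjugacy, centralizers, and translation lengths. Garside groups and lattices in buildings of type $\widetilde A_n$ were shown to be weakly modular by Haettel and Huang \cite{HH}, and they too have normal forms. Each of these normal forms relies on convexity, on a lattice structure, or on a Helly property. None of these is assumed in a general weakly modular graph, where even medians need not be unique.

\subsubsection*{Metric graph theory}
Fixed point theorems show the same pattern. A nonexpansive self-map of a finite median graph preserves a cube \cite{BV}, and a finite group acting on a locally finite weakly bridged graph preserves a clique \cite{CO}. The proofs use hyperplanes or dismantlability, which are again special to the subclass.

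\subsection{Main results}
Let $T$ be a nonexpansive self-map of a graph $G=(V,E)$. Its \emph{displacement function}, its \emph{translation length}, and its sets of \emph{almost fixed points} are
\[
\delta_T(z)=d(z,Tz),\qquad \tau(T)=\lim_{n\to\infty}\frac{d(x,T^nx)}{n},\qquad X_K(T)=\{z:\delta_T(z)\le K\}.
\]
The limit exists by subadditivity and does not depend on $x$. Here is our main result on groups.

\begin{theorem}\label{t:groups}
Let a group $\Gamma$ act geometrically on a weakly modular graph. Then:
\begin{itemize}
\item[(1)] the conjugacy problem in $\Gamma$ is solvable;
\item[(2)] the centralizer of every element is of type $FP_\infty$, and in particular finitely generated;
\item[(3)] for every $K$, the elements $g$ with $\tau(g)\le K$ form finitely many conjugacy classes, and in particular so do the torsion elements;
\item[(4)] there is $\varepsilon>0$ such that $\tau(g)\ge\varepsilon$ for all $g$ of infinite order, so $\Gamma$ contains no $BS(m,n)$ with $|m|\ne|n|$;
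\item[(5)] finitely generated abelian subgroups are undistorted, and virtually torsion-free solvable subgroups are finitely generated and virtually abelian.
\end{itemize}
\end{theorem}

To our knowledge, each of these five assertions is new even for groups acting on modular graphs.

In a CAT(0) space the displacement function of an isometry is convex, and its infimum is the translation length. Theorem \ref{t:groups} is deduced from a coarse form of these two facts, which requires no group action. Below, $P_\rho$ denotes the Rips complex.

\begin{theorem}\label{t:disp}
Let $G$ be a weakly modular graph with degrees at most $D$, and let $T$ be a nonexpansive self-map of $G$. There is a constant $\kappa$, depending only on $D$, such that:
\begin{itemize}
\item[(1)] $\tau(T)\le\min\delta_T\le\tau(T)+\kappa$;
\item[(2)] for every $K$, any two vertices of $X_K(T)$ are joined by a path in $X_{K+\kappa}(T)$.
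\end{itemize}
Moreover, for all $k,\rho\ge0$ there are $\kappa',\rho'$, depending only on $D,k,\rho$, such that:
\begin{itemize}
\item[(3)] for every $K$, each reduced $k$--cycle of $P_\rho(X_K(T))$ is a boundary in $P_{\rho'}(X_{K+\kappa'}(T))$.
\end{itemize}
\end{theorem}

In particular, a nonexpansive self-map of a finite weakly modular graph moves some vertex by at most $\kappa$, whatever the size of the graph. The antipodal map of the $D$--cube shows that $\kappa$ has to depend on $D$.

First (Section \ref{s:fill}) we prove two auxiliary statements, one on filling cycles and one on dimension. They make fixed point theory applicable to $G$, with errors depending only on $D$.

Next (Section \ref{s:disp}) we prove Theorem \ref{t:disp}. Given a finite set $A$ of vertices, we push $Tz$ towards $A$ along geodesics that approach all vertices of $A$ at once. An almost fixed point $z$ of this procedure lies, up to a constant, between $Tz$ and every vertex of $A$. For suitable $A$ this bounds $\delta_T(z)$. Letting $A$ vary in a simplicial complex produces chains of almost fixed points.

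Finally (Section \ref{s:groups}) we deduce Theorem \ref{t:groups}. The delicate point is (4). If an element of infinite order had translation length zero, then the almost fixed points of its powers would fill cubes of too large a dimension.

We do not decide whether weakly modular groups are biautomatic, and we do not settle the question on weakly modular complexes in \cite[Section 9.4]{CCHO}.

\section{Preliminaries}

\subsection{Basic notions}
From now on, $G=(V,E)$ is a weakly modular graph with degrees at most $D$. We write $B_s(x)$ for balls and
\[
I(u,v)=\{p:d(u,p)+d(p,v)=d(u,v)\}
\]
for intervals. A neighbor $e$ of $z$ \emph{approaches} $a$ if $d(e,a)<d(z,a)$. A set $S\subseteq V$ is \emph{star-shaped} at $w\in S$ if $I(w,p)\subseteq S$ for all $p\in S$. For example, a ball is star-shaped at its center.

For $S\subseteq V$, let $\Delta(S)$ be the simplicial complex of all finite nonempty subsets of $S$. The \emph{Rips complex} $P_r(S)$ consists of those of diameter at most $r$. We view its points as probability measures on $S$. Chain complexes $C_*(\cdot)$ have integer coefficients, and all chain maps between them are assumed to preserve the augmentation. A chain is \emph{supported} in $S$ if all its vertices belong to $S$.

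An action on a graph is \emph{geometric} if vertex stabilizers are finite and there are finitely many orbits of vertices and edges. The degrees are then bounded.

\subsection{Further notions}
A triple $v_1v_2v_3$ is a \emph{metric triangle} if its three intervals meet only in their common ends. It is a \emph{quasi-median} of $x_1,x_2,x_3$ if, in addition,
\[
d(x_i,x_j)=d(x_i,v_i)+d(v_i,v_j)+d(v_j,x_j)\qquad(i\ne j).
\]
Every triple of vertices has a quasi-median.

\begin{lemma}[\cite{Che}; see {\cite[Lemma 2.2]{CCHO}}]\label{l:triangle}
If $v_1v_2v_3$ is a metric triangle of $G$, then $d(v_1,\cdot)$ is constant on $I(v_2,v_3)$. In particular, the three sides have equal length.
\end{lemma}

Put $c(s)=2s(D+1)^s$. The next lemma is related to the stability of intervals \cite[Lemma 6.5]{CCGHO}.

\begin{lemma}\label{l:common}
For all $u,x\in V$ and every integer $s\ge0$ there is $w\in B_{c(s)}(x)$ that belongs to $I(u,a)$ for all $a\in B_s(x)$.
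\end{lemma}

\begin{proof}
For any $p,a\in V$, let $u'p'a'$ be a quasi-median of $u,p,a$. Then $u'\in I(u,p)\cap I(u,a)$, and $d(u',a)\le d(p,a)$ by Lemma \ref{l:triangle}.

Enumerate $B_s(x)$ as $a_1=x,a_2,\dots,a_n$, where $n\le(D+1)^s$. Set $w_1=x$, and let $w_{i+1}$ be the vertex $u'$ obtained for $p=w_i$ and $a=a_{i+1}$. Then $d(w_{i+1},x)\le d(w_i,x)+2s$, and $w=w_n$ is as required.
\end{proof}

\begin{lemma}\label{l:move}
Let $p,z,a,w$ be vertices of $G$.
\begin{itemize}
\item[(1)] If $z\notin I(p,a)$, then $z$ has a neighbor $u\in I(z,p)$ with $d(u,a)\le d(z,a)$.
\item[(2)] Suppose that $z\in I(p,a)\cap I(p,w)$. If $p$ has a neighbor that approaches $w$ but not $a$, then so does $z$.
\end{itemize}
\end{lemma}

\begin{proof}
To (1): Let $z'p'a'$ be a quasi-median of $z,p,a$. If $z'\ne z$, take a neighbor of $z$ in $I(z,z')$. If $z'=z$, then $p'\ne z$, because $z\notin I(p,a)$. Take a neighbor $u$ of $z$ in $I(z,p')$. Lemma \ref{l:triangle} gives $d(u,a')=d(z,a')$, whence $d(u,a)\le d(z,a)$.

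To (2): By induction along a shortest $(p,z)$--path we may assume that $z$ is adjacent to $p$. Let $e$ be the given neighbor of $p$. Then $e\ne z$, and $k:=d(e,w)=d(z,w)=d(p,w)-1\ge1$. Hence $e$ and $z$ have a common neighbor $v$ with $d(v,w)=k-1$: take $v=w$ if $k=1$, and use (TC) or (QC) otherwise. Finally,
\[
d(v,a)\ge d(e,a)-1\ge d(p,a)-1=d(z,a).\qedhere
\]
\end{proof}

\section{Fillings and dimension}\label{s:fill}

\subsection{Main results}
Define $r_1=1$ and $r_{k+1}=2c(r_k)+4r_k$, and set $N=2^{2D+1}-1$.

\begin{proposition}\label{p:carrier}
Let $Y$ be a finite polyhedral complex of dimension at most $n$, where $n\ge1$. Let $\Phi$ assign a nonempty finite set of vertices of $G$ to each cell of $Y$. Suppose that for each cell $\sigma$ of positive dimension there is a star-shaped set $\Sigma$ with
\[
\Phi(\sigma')\subseteq\Sigma\subseteq\Phi(\sigma)\quad\text{for all proper faces $\sigma'$ of $\sigma$.}
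\]
Then there is a chain map $f\colon C_*(Y)\to C_*(P_{r_n}(V))$ such that each $f(\sigma)$ is supported in $\Phi(\sigma)$.
\end{proposition}

\begin{proposition}\label{p:dim}
For every integer $R\ge0$ there is $m$, depending only on $D$ and $R$, with the following property. For every finite nonempty $S\subseteq V$ there exist a finite simplicial complex $\cN$ of dimension at most $N$, a label $z_U\in S$ for each vertex $U$ of $\cN$, and a chain map $\nu\colon C_*(P_R(S))\to C_*(\cN)$ such that:
\begin{itemize}
\item[(i)] labels of adjacent vertices are at distance at most $m$;
\item[(ii)] if $U$ occurs in $\nu(e)$ for a simplex $e$, then $z_U$ is within distance $m$ of each vertex of $e$.
\end{itemize}
\end{proposition}

It is essential that $N$ does not depend on $R$.

\subsection{Proof of Proposition \ref{p:carrier}}
The argument is of the kind used to derive homological finiteness from confluence of rewriting systems; compare \cite{Sq}.

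We define a free chain complex $\cC$ in which every basis element has a finite \emph{support} in $V$. For $S\subseteq V$, we denote by $\cC(S)$ the span of the basis elements whose support is contained in $S$. The basis of $\cC_0$ is $V$, and $v$ has support $\{v\}$. For $j\ge1$, the basis of $\cC_j$ consists of the pairs $(U,\zeta)$, where $U\ne\emptyset$ has diameter at most $r_j$ and $\zeta\in\cC_{j-1}(U)$ is a reduced cycle. Such a pair has support $U$ and boundary $\zeta$. Note that $\cC(S)\cap\cC(S')=\cC(S\cap S')$.

\begin{lemma}\label{l:acyclic}
If $S$ is finite and star-shaped, then the reduced homology of $\cC(S)$ vanishes.
\end{lemma}

\begin{proof}
Let $S$ be star-shaped at $w$, and let $\zeta\in\cC_k(S)$ be a reduced cycle. We use induction on $k$ and, for fixed $k$, on $|S|$. The case $k=0$ holds because $S$ is connected. If $S=\{w\}$, then $\zeta$ is the boundary of $(S,\zeta)$.

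Otherwise let $v\in S$ be farthest from $w$. Then $S\setminus\{v\}$ is star-shaped. Write $\zeta=\zeta_v+\zeta'$, where $\zeta_v$ collects the basis elements whose support contains $v$. Since $\partial\zeta_v=-\partial\zeta'$, we have
\[
\partial\zeta_v\in\cC_{k-1}(A),\qquad\text{where }A=(S\cap B_{r_k}(v))\setminus\{v\}.
\]
By Lemma \ref{l:common}, there is $w'\in B_{c(r_k)}(v)$ lying in $I(w,a)$ for all $a\in A$. The set $S'=\bigcup_{a\in A}I(w',a)$ is contained in $S$, and it is empty or star-shaped at $w'$. It avoids $v$, because $v\in I(w,a)$ would make $a$ farther from $w$ than $v$.

By induction on $k$, we have $\partial\zeta_v=\partial\eta$ for some $\eta\in\cC_k(S')$. The cycle $\zeta_v-\eta$ belongs to $\cC(U)$, where $U=S'\cup\{v\}\subseteq B_{c(r_k)+2r_k}(v)$. So it is the boundary of the basis element $(U,\zeta_v-\eta)$. Therefore $\zeta$ is homologous to $\zeta'+\eta\in\cC_k(S\setminus\{v\})$, and induction on $|S|$ applies.
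\end{proof}

Lemma \ref{l:acyclic} and induction on dimension give a chain map $C_*(Y)\to\cC$ sending each $\sigma$ into $\cC(\Phi(\sigma))$. Since simplices are acyclic, there is also a chain map $\cC\to C_*(\Delta(V))$ sending each basis element with support $U$ into $C_*(\Delta(U))$. The composition is the required map $f$. \qed

\subsection{Proof of Proposition \ref{p:dim}}
We will cover $P_R(S)$ by recording how a measure is approached from a base-point.

For a vertex $z$, a neighbor $e$ of $z$, and $y\in V$, let $\theta_y(z,e)$ be the distance from $y$ to the set of vertices that $e$ does not approach. This set contains $z$. Thus $\theta_y(z,e)>s$ if and only if $e$ approaches all vertices of $B_s(y)$. For $\mu\in P_R(S)$ put $\theta_\mu=\sum_y\mu(y)\theta_y$. As $\theta_y$ is $1$--Lipschitz in $y$,
\begin{equation}\label{e:theta}
|\theta_\mu-\theta_y|\le R\qquad\text{for all }y\in\supp\mu.
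\end{equation}

Fix a total order on $V$ and a base-point $x_0$. Let $L=\max_{y\in S}d(x_0,y)$, and choose real numbers $0<\varepsilon_0<\varepsilon_1<\dots<\varepsilon_L<1$. Put $q=2D+1$ and
\[
s_0=0,\qquad s_i=c(s_{i-1}+R+1)+R+2\quad(1\le i\le q).
\]

Fix $\mu$ and $i$, and let $z^0$ be a vertex at distance at most $L$ from each vertex of $\supp\mu$. The \emph{greedy path} $(z^0,z^1,\dots)$ is defined as follows: $z^{t+1}$ is the first neighbor $e$ of $z^t$ with $\theta_\mu(z^t,e)>s_i$, and the path ends if there is no such neighbor. By \eqref{e:theta}, every step approaches all of $\supp\mu$, so there are at most $L$ steps. Define
\[
b_t=\min\{|\theta_\mu(z^u,e)-s_i|:\ u\le t,\ e\text{ is a neighbor of }z^u\}.
\]
An initial segment $(z^0,\dots,z^t)$ of the greedy path is an \emph{$i$--run} of $\mu$ if the following two conditions hold:
\begin{itemize}
\item[(R1)] $t=0$ or $b_{t-1}\ge\varepsilon_{t-1}$;
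\item[(R2)] $b_t\le\varepsilon_t$, or $\theta_\mu(z^t,e)\le s_i$ for all neighbors $e$ of $z^t$.
\end{itemize}

\begin{claim}\label{c:runs}
The measure $\mu$ has one or two $i$--runs starting at $z^0$. The measures having a given path as an $i$--run form a closed set.
\end{claim}

\begin{proof}
The first $t$ satisfying (R2) gives a run. If runs end at $t<t'$, then the greedy path continues after $z^t$. Hence
\[
\varepsilon_{t'-1}\le b_{t'-1}\le b_t\le\varepsilon_t,
\]
which forces $t'=t+1$. For the second assertion, note that under (R1) the strict inequalities defining the first $t$ steps can be replaced by $\theta_\mu\ge s_i+\varepsilon_{t-1}$. All conditions are then closed.
\end{proof}

An \emph{itinerary} of $\mu$ is a sequence consisting of a $1$--run, a $2$--run, \dots, a $q$--run, where the first run starts at $x_0$ and each further run starts at the end of the preceding one. By Claim \ref{c:runs}, each measure has at least one and at most $2^q=N+1$ itineraries.

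\begin{claim}\label{c:near}
If an itinerary of $\mu$ ends at $z$, then $d(z,y)\le c(s_q+R)$ for all $y\in\supp\mu$.
\end{claim}

\begin{proof}
By \eqref{e:theta}, each step of the $i$--run and of the later runs approaches all vertices of $B_{s_i-R}(y)$. Consequently,
\begin{equation}\label{e:between}
z\in I(p,a)\quad\text{for all vertices $p$ of the $i$--run and all }a\in B_{s_i-R}(y).
\end{equation}

First suppose that some $i$--run ends at a vertex $p$ with $\theta_\mu(p,e)\le s_i$ for all neighbors $e$. Lemma \ref{l:common} gives $w\in B_{c(s_i+R)}(y)$ lying in $I(p,a)$ for all $a\in B_{s_i+R}(y)$. If $w\ne p$, then a neighbor $e\in I(p,w)$ of $p$ has $\theta_y(p,e)>s_i+R$, contrary to \eqref{e:theta}. So $w=p$ and $d(z,y)\le d(p,y)\le c(s_q+R)$.

We now show that this always happens. Otherwise, by (R2), each $i$--run contains a vertex $p_i$ having a neighbor $e_i$ with
\[
|\theta_y(p_i,e_i)-s_i|<R+1.
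\]
Thus $e_i$ approaches all of $B_{s_i-R-1}(y)$, but does not approach some $a_i\in B_{s_i+R+1}(y)$. For $j<i$ we have
\[
a_j\in B_{s_{i-1}+R+1}(y)\subseteq B_{s_i-R}(y).
\]
We distinguish two cases for the index $i$.

\smallskip\noindent\textbf{Case 1.} $z\notin I(p_i,a_i)$.

By Lemma \ref{l:move}(1), $z$ has a neighbor $u_i\in I(z,p_i)$ with $d(u_i,a_i)\le d(z,a_i)$. For $j<i$ we have $z\in I(p_i,a_j)$ by \eqref{e:between}, so $d(u_i,a_j)=d(z,a_j)+1$. Hence different indices in Case 1 yield different neighbors of $z$.

\smallskip\noindent\textbf{Case 2.} $z\in I(p_i,a_i)$.

By Lemma \ref{l:common} and the choice of $s_i$, some $w\in B_{s_i-R-2}(y)$ belongs to $I(p_i,a_j)$ for all $j<i$. Then $e_i$ approaches $w$, and $z\in I(p_i,w)$ by \eqref{e:between}. By Lemma \ref{l:move}(2), $z$ has a neighbor $v_i$ that approaches $w$ but not $a_i$. For $j<i$ we have $w\in I(z,a_j)$, so $v_i$ approaches $a_j$. Hence different indices in Case 2 also yield different neighbors of $z$.

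\smallskip
Each case thus occurs at most $D$ times, which contradicts $q=2D+1$.
\end{proof}

For each itinerary, let $U$ be the set of measures having this itinerary. The nonempty sets $U$ form a finite closed cover of $P_R(S)$ of multiplicity at most $N+1$. Let $\cN$ be its nerve, and let $z_U$ be any vertex in the support of a measure in $U$.

By Lebesgue's lemma for closed covers, $P_R(S)$ has a subdivision such that members of the cover meeting a common simplex have a common point. Sending each vertex of this subdivision to a member containing it defines a simplicial map to $\cN$. Let $\nu$ be the subdivision operator followed by this map. By Claim \ref{c:near}, the supports of all measures in $U$ are within distance $2c(s_q+R)$ of $z_U$. So (i) and (ii) hold with $m=4c(s_q+R)$. \qed

\section{Displacement functions}\label{s:disp}

\subsection{Main result}
For a finite nonempty set $A\subseteq V$, let $A^+$ be the set of vertices at distance at most $c(\diam A)$ from $A$. Put $A^{(0)}=A$ and $A^{(j+1)}=(A^{(j)})^+$. By Lemma \ref{l:common},
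\begin{equation}\label{e:plus}
\text{for every $y\in V$, some $w\in A^{(j+1)}$ lies in $I(y,a)$ for all $a\in A^{(j)}$.}
\end{equation}
Fix $k\ge0$, and set $n=k+N+1$ and $r=r_n$. Define
\[
H_0(A)=A^{(n+1)},\qquad H_{j+1}(A)=\bigcup_{p,p'\in H_j(A)}I(p,p'),\qquad H(A)=H_n(A).
\]
All these sets contain $A$ and increase with $A$ and with $j$. We have $H(\{x\})=\{x\}$, and $\diam H(A)$ is bounded in terms of $D$, $k$, and $\diam A$.

\begin{proposition}\label{p:transfer}
There is $\kappa_k$, depending only on $D$ and $k$, with the following property. Let $T$ be a nonexpansive self-map of $G$. Let $\cA$ be a finite family of finite nonempty subsets of $V$, ordered by inclusion, whose order complex $Y$ has dimension at most $k$. Then there is a chain map $t\colon C_*(Y)\to C_*(P_r(V))$ such that, for each simplex $\beta=(A_0\subset\dots\subset A_i)$ of $Y$, every vertex $z$ of $t(\beta)$ belongs to $H(A_i)$ and satisfies
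\begin{equation}\label{e:main}
d(Tz,z)+d(z,a)\le d(Tz,a)+\kappa_k\qquad\text{for all }a\in A_0.
\end{equation}
\end{proposition}

The map $t$ is a chain-level version of Dold's fixed point transfer \cite{Do,DP}. For one parameter, the idea goes back to Browder \cite{Bw}.

\subsection{Proof of Proposition \ref{p:transfer}}
Let $S$ be a ball containing $H(A)$ for all $A\in\cA$. Apply Proposition \ref{p:dim} to $S$ with $R=r$, and let $m$, $\cN$, $z_U$, $\nu$ be the result. Let $\cN^*$ be the cone over $\cN$, and let $C=C_*(\Delta(S))$. Since $\cN^*$ is acyclic, $\nu$ extends to a chain map $\nu\colon C\to C_*(\cN^*)$.

The complex $Y\times\cN^*$ has dimension at most $n$. Consider a cell $\beta\times\sigma$ of dimension $j$, where $\beta=(A_0\subset\dots\subset A_i)$. If $\sigma$ contains the apex of the cone, put $\Phi(\beta\times\sigma)=S$. Otherwise, let $\Phi(\beta\times\sigma)$ be the set of all $p\in H_j(A_i)$ such that, for some vertex $U$ of $\sigma$ and $y=Tz_U$,
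\begin{equation}\label{e:Phi}
d(y,p)+d(p,a)\le d(y,a)+2mj\qquad\text{for all }a\in A_0^{(n-j)}.
\end{equation}

\begin{claim}
The assignment $\Phi$ satisfies the hypotheses of Proposition \ref{p:carrier}.
\end{claim}

\begin{proof}
All values of $\Phi$ are contained in the star-shaped set $S$. This settles the cells for which $\sigma$ contains the apex.

For any other cell, choose a vertex $U$ of $\sigma$ and put $y=Tz_U$. By \eqref{e:plus}, there is $w\in A_0^{(n-j+1)}\subseteq H_0(A_i)$ lying in $I(y,a)$ for all $a\in A_0^{(n-j)}$. In particular, $w\in\Phi(\beta\times\sigma)$, so this set is nonempty.

Let $j\ge1$, and let $p$ belong to the value of $\Phi$ on a proper face. The face has smaller dimension, its least set contains $A_0$, and its greatest set is contained in $A_i$. Hence $p\in H_{j-1}(A_i)$ and
\[
d(y',p)+d(p,w)\le d(y',w)+2m(j-1),
\]
where $y'=Tz_{U'}$ for some vertex $U'$ of $\sigma$. Since $d(y,y')\le m$, we obtain
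\[
d(y,p)+d(p,w)\le d(y,w)+2mj.
\]
By the triangle inequality, the same holds for every $p'\in I(w,p)$ in place of $p$. By the choice of $w$, such a vertex $p'$ satisfies \eqref{e:Phi}. It also lies in $H_j(A_i)$. Thus we can take for $\Sigma$ the union of the intervals $I(w,p)$ over all these $p$, which is star-shaped at $w$.
\end{proof}

Let $f\colon C_*(Y)\otimes C_*(\cN^*)\to C_*(P_r(S))$ be given by Proposition \ref{p:carrier}, and put
\[
F=f\circ(1\otimes\nu)\colon\ C_*(Y)\otimes C\longrightarrow C_*(P_r(S))\subseteq C.
\]
We will take the trace of $F$ over $C$. Order the vertices of $S$, and let $\mathrm{AW}\colon C\to C\otimes C$ be the Alexander--Whitney diagonal,
\[
\mathrm{AW}(v_0\dots v_l)=\sum_h(v_0\dots v_h)\otimes(v_h\dots v_l).
\]
Since $C$ is free of finite rank, it has a dual complex $C^\vee$. With the usual signs, the coevaluation $\ZZ\to C\otimes C^\vee$ and the evaluation $C\otimes C^\vee\to\ZZ$ commute with the differentials. Define $t$ as the composition
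\[
C_*(Y)\to C_*(Y)\otimes C\otimes C^\vee\xrightarrow{\ (\mathrm{AW}\circ F)\otimes1\ }C\otimes C\otimes C^\vee\to C,
\]
where the last arrow is the evaluation of the last two factors. Then $t$ commutes with the differentials. Explicitly,
\begin{equation}\label{e:trace}
t(\beta)=\sum_e\pm(1\otimes e^*)\,\mathrm{AW}\,F(\beta\otimes e),
\end{equation}
where $e$ ranges over the simplices of $\Delta(S)$ and the $e^*$ form the dual basis.

For a vertex $\beta$ of $Y$, the augmentation of $t(\beta)$ equals $\sum_e(-1)^{\dim e}e^*F(\beta\otimes e)$. This is the Lefschetz number of a chain self-map of the acyclic complex $C$, so it equals $1$ by the Hopf trace formula. Hence $t$ preserves the augmentation.

By \eqref{e:trace}, each simplex of $t(\beta)$ is a face of a simplex $e'$ of some $F(\beta\otimes e)$ such that $e\subseteq e'$. As $e'$ has diameter at most $r$, the image of $t$ lies in $C_*(P_r(S))$. Moreover, $e$ is itself a simplex of $P_r(S)$, so $\nu(e)$ is a chain of $\cN$. Therefore $e'\subseteq\Phi(\beta\times\sigma)$ for some simplex $\sigma$ of $\cN$ occurring in $\nu(e)$.

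Let $z$ be a vertex of $e'$. Then $z\in H(A_i)$, and $p=z$ satisfies \eqref{e:Phi} with $y=Tz_U$ for a vertex $U$ of $\sigma$. By Proposition \ref{p:dim}(ii),
\[
d(y,Tz)\le d(z_U,z)\le m+r.
\]
This gives \eqref{e:main} with $\kappa_k=2mn+2(m+r)$. \qed

\subsection{Proof of Theorem \ref{t:disp}}
To (1): The lower bound follows from $d(z,T^Jz)\le J\delta_T(z)$. For the upper bound we use a telescoping sum, as is done for convex metric spaces; compare \cite{GV}.

Fix $x\in V$ and $J\ge1$. Apply Proposition \ref{p:transfer} with $k=0$ to the single set $A=\{Tx,\dots,T^Jx\}$. The chain $t(A)$ has augmentation $1$, so it contains a vertex $z$. For $1\le j\le J$, inequality \eqref{e:main} gives
\[
\delta_T(z)\le d(Tz,T^jx)-d(z,T^jx)+\kappa_0\le d(z,T^{j-1}x)-d(z,T^jx)+\kappa_0.
\]
Summing over $j$ yields $\delta_T(z)\le d(x,T^Jx)/J+\kappa_0$. Letting $J\to\infty$, we get $\min\delta_T\le\tau(T)+\kappa_0$.

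\smallskip
For the other two assertions, note that if $a\in X_K(T)$, then $d(Tz,a)\le d(z,a)+K$ for all $z$. Consequently,
\begin{equation}\label{e:sub}
\text{if all sets of $\cA$ lie in $X_K(T)$, then all chains $t(\beta)$ are supported in $X_{K+\kappa_k}(T)$.}
\end{equation}

To (2): Let $x,y\in X_K(T)$ be distinct. Take $k=1$ and $\cA=\{\{x\},\{y\},\{x,y\}\}$. Since $H(\{x\})=\{x\}$, we have $t(\{x\})=x$, and similarly $t(\{y\})=y$. By \eqref{e:sub}, $x$ and $y$ are joined by an edge path in $P_r(X_{K+\kappa_1}(T))$. Replace each edge by a shortest path of $G$. As $\delta_T$ is $2$--Lipschitz, the resulting path lies in $X_{K+\kappa_1+r}(T)$. So (1) and (2) hold with $\kappa=\max(\kappa_0,\kappa_1+r_{N+2})$.

To (3): Let $\zeta$ be a reduced $k$--cycle of $P_\rho(X_K(T))$, supported in a finite set $W\subseteq X_K(T)$. Apply Proposition \ref{p:transfer}, with $k+1$ in place of $k$, to the family of nonempty subsets of $W$ with at most $k+2$ elements. Then $Y$ is the barycentric subdivision of the $(k+1)$--skeleton of $\Delta(W)$.

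Put $X=X_{K+\kappa_{k+1}}(T)$, and let $t'$ be the subdivision operator followed by $t$. Since $\zeta$ bounds in the $(k+1)$--skeleton of $\Delta(W)$, the cycle $t'(\zeta)$ bounds in $P_r(X)$ by \eqref{e:sub}. On the $k$--skeleton of $P_\rho(W)$, both $t'$ and the inclusion are carried by the acyclic carrier $e\mapsto\Delta(H(e)\cap X)$. Choose $\rho'\ge r$ that bounds $\diam H(e)$ whenever $\diam e\le\rho$. Then $\zeta$ is homologous to $t'(\zeta)$ in $P_{\rho'}(X)$, and so it bounds there. \qed

\section{Weakly modular groups}\label{s:groups}

In this section we prove Theorem \ref{t:groups}. Let $\Gamma$ act geometrically on $G$. Fix a vertex $x$ and a number $R_0$ such that every vertex is within distance $R_0$ of $\Gamma x$. The sets
\[
F_K=\{\gamma\in\Gamma:d(x,\gamma x)\le K\}
\]
are finite. The set $F_{2R_0+1}$ generates $\Gamma$, and the corresponding word length satisfies $|\gamma|\le d(x,\gamma x)+1$ and $d(x,\gamma x)\le(2R_0+1)|\gamma|$. We will repeatedly use that
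\begin{equation}\label{e:conj}
z\in X_K(g)\ \text{ and }\ d(z,\gamma x)\le R_0\quad\Longrightarrow\quad\gamma^{-1}g\gamma\in F_{K+2R_0}.
\end{equation}

\subsection{Application I: Conjugacy and centralizers}
To (1): Suppose that $h=\gamma^{-1}g\gamma$, and put $K=(2R_0+1)\max(|g|,|h|)$. Then $x,\gamma x\in X_K(g)$. By Theorem \ref{t:disp}(2), there is a path $(x=z_0,\dots,z_l=\gamma x)$ in $X_{K+\kappa}(g)$, and we may assume $l\ge1$ by allowing repeated vertices. Choose $\gamma_i$ with $d(z_i,\gamma_ix)\le R_0$, where $\gamma_0=1$ and $\gamma_l=\gamma$.

The elements $g_i=\gamma_i^{-1}g\gamma_i$ lead from $g$ to $h$. Consecutive ones are conjugate by the generator $\gamma_i^{-1}\gamma_{i+1}$, and by \eqref{e:conj} they all satisfy
\[
|g_i|\le K+\kappa+2R_0+1.
\]
Thus $g$ and $h$ are conjugate if and only if they are connected by conjugations by generators inside the ball of this radius in $\Gamma$. The word problem in $\Gamma$ is solvable, by the quadratic isoperimetric inequality \cite[Theorem 9.1]{CCHO}. Hence this condition can be checked by a finite search.

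To (2): The centralizer $Z(g)$ preserves $X_K(g)$. If $\gamma^{-1}g\gamma=\gamma'^{-1}g\gamma'$, then $\gamma'\gamma^{-1}\in Z(g)$. So \eqref{e:conj} shows that $Z(g)$ has finitely many orbits on $X_K(g)$. The complexes $P_K(X_K(g))$ therefore form a cocompact filtration of the contractible complex $\Delta(V)$, on which $Z(g)$ acts with finite cell stabilizers.

By Brown's criterion \cite[Theorem 2.2]{Br}, a group with such a filtration is of type $FP_\infty$ provided that, in each degree, the reduced homology of every term dies in some later term. This holds by Theorem \ref{t:disp}(3).

To (3): If $\tau(g)\le K$, then $X_{K+\kappa}(g)\ne\emptyset$ by Theorem \ref{t:disp}(1). By \eqref{e:conj}, $g$ is conjugate into the finite set $F_{K+\kappa+2R_0}$. Torsion elements have translation length $0$. \qed

\subsection{Application II: Translation lengths}
Put $l=N+1$, and let $Q=[0,\infty)^l$ with its standard cubulation. For a cube $\sigma$ of $Q$, let $\tp(\sigma)$ be its coordinatewise largest corner. We use the $\ell_\infty$--metric on $\RR^l$.

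\begin{lemma}\label{l:cube}
There is no family of sets $Y_n\subseteq V$, indexed by the vertices $n$ of $Q$, with the following two properties:
\begin{itemize}
\item[(a)] for every $s$ there is $\omega(s)$ such that $d(Y_n,Y_{n'})\le s$ implies $\|n-n'\|\le\omega(s)$;
\item[(b)] for some $\rho$ there is a chain map $f\colon C_*(Q)\to C_*(P_\rho(V))$ such that each $f(\sigma)$ is supported in $Y_{\tp(\sigma)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $m$ be given by Proposition \ref{p:dim} for $R=\rho$. Put $\omega=\omega(m)$, and let $Q'=[0,M]^l$ for an integer $M>2\omega$. Let $S$ be the set of vertices occurring in the chains $f(\sigma)$ with $\sigma\subseteq Q'$. Take $\cN$, $z_U$, and $\nu$ for this set $S$.

Map each vertex $U$ of $\cN$ to some $n$ with $z_U\in Y_n$, and extend affinely to a map $\cN\to\RR^l$. Composing with $\nu f$ gives a chain map $\Theta$ from $C_*(Q')$ to the singular chains of $\RR^l$. By (a) and Proposition \ref{p:dim}(ii), $\Theta(\sigma)$ lies in the $\omega$--neighborhood of $\sigma$.

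These neighborhoods are convex, so they form an acyclic carrier. Hence $\Theta(\partial Q')$ is homologous to $\partial Q'$ in the $\omega$--neighborhood of $\partial Q'$. This neighborhood misses the center of $Q'$, so $\Theta(\partial Q')\ne0$. On the other hand, $\cN$ has no simplices of dimension $l$, whence $\Theta(\partial Q')=\partial\Theta(Q')=0$. This is a contradiction.
\end{proof}

To (4): Suppose that $g$ has infinite order and $\tau(g)=0$. Choose distinct primes $p_1,\dots,p_l$, let $P$ be their product, and put
\[
\pi(n)=p_1^{n_1}\cdots p_l^{n_l},\qquad g_n=g^{\pi(n)}.
\]
We construct a chain map $f$ on $C_*(Q)$ and constants $K_j,\rho_j$ such that, for every $j$--cube $\sigma$, the chain $f(\sigma)$ lies in $P_{\rho_j}(X_{K_j}(g_{\tp(\sigma)}))$.

Since $\tau(g_n)=0$, Theorem \ref{t:disp}(1) defines $f$ on vertices, with $K_0=\kappa$. Let $\sigma$ be a $(j+1)$--cube. For each facet $\sigma'$ of $\sigma$, the element $g_{\tp(\sigma)}$ is a power of $g_{\tp(\sigma')}$ with exponent at most $P$. Hence $f(\partial\sigma)$ is a reduced cycle of $P_{\rho_j}(X_{PK_j}(g_{\tp(\sigma)}))$. Theorem \ref{t:disp}(3) provides $f(\sigma)$, with constants $K_{j+1}\ge K_j$ and $\rho_{j+1}\ge\rho_j$ that do not depend on $\sigma$. Thus the sets $Y_n=X_{K_l}(g_n)$ satisfy (b).

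Next, let $z\in Y_n$ and $z'\in Y_{n'}$ with $d(z,z')\le s$. Both $g_n$ and $g_{n'}$ move $z$ by at most $K_l+2s$. By \eqref{e:conj}, the pair $(g_n,g_{n'})$ is conjugate to a pair $(u,u')$ of elements of the finite set $F_{K_l+2s+2R_0}$. These elements have infinite order and satisfy $u^{\pi(n')}=u'^{\pi(n)}$. So the pair $(u,u')$ determines the ratio $\pi(n)/\pi(n')$, and hence $n-n'$. This proves (a), contrary to Lemma \ref{l:cube}.

Therefore $\tau(g)>0$ for all $g$ of infinite order. By (3), $\tau$ takes finitely many values in $(0,1]$, which gives $\varepsilon$. Finally, $BS(m,n)$ contains an element $a$ of infinite order with $a^m$ conjugate to $a^n$. If this group embeds in $\Gamma$, then $|m|\tau(a)=|n|\tau(a)$, so $|m|=|n|$. \qed

\subsection{Application III: Abelian and solvable subgroups}
With (4) available, assertion (5) follows by the method of Gersten and Short \cite{GS} and Conner \cite{Co}. We give the details.

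Let $A\le\Gamma$ be torsion-free abelian. If $A$ contained $\ZZ^l$, then the sets $Y_n=\{n'\cdot x:n'\in\ZZ^l,\ \|n'-n\|\le1\}$ would contradict Lemma \ref{l:cube}. Indeed, (a) holds because the action is proper. For (b), choose $f(\sigma)$ inductively in the simplex spanned by the images of the corners of $\sigma$. So $A$ has rank at most $N$.

The function $\tau$ is homogeneous and subadditive on $A$, and thus it extends to a seminorm on $A\otimes\RR$. Every line through the origin has nonzero elements of $A$ arbitrarily close to it. Hence, by (4), this seminorm is a norm, and $A$ is discrete for it. Therefore $A$ is finitely generated. It is undistorted because $\tau(a)\le d(x,ax)$. The same then holds for all finitely generated abelian subgroups, since they are virtually torsion-free.

Now let $H\le\Gamma$ be torsion-free and solvable. We use two theorems of Mal'cev (see \cite{Se}): a solvable group whose abelian subgroups are all finitely generated is polycyclic, and a polycyclic group has a finite index subgroup with nilpotent commutator subgroup. So $H$ is finitely generated and has such a subgroup $H_1$.

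Every nilpotent subgroup of $H$ is abelian. Otherwise it would contain elements $a,b$ whose commutator $g\ne1$ commutes with both. Then $g^{n^2}=[a^n,b^n]$ would give $\tau(g)=0$, contrary to (4).

Thus $A=[H_1,H_1]$ is free abelian of finite rank. The conjugation action of $H_1$ preserves the lattice $A$ and the norm $\tau$, so its kernel $H_2$ has finite index in $H_1$. The commutator subgroup of $H_2$ is central in $H_2$. Hence $H_2$ is nilpotent, and therefore abelian. Passing to finite index supergroups, we obtain (5). This completes the proof of Theorem \ref{t:groups}. \qed

\medskip
Our method treats one map at a time. The following questions, which concern several maps, remain open.

\begin{question}
Is there a function $\kappa(D)$ such that every finite group of automorphisms of a weakly modular graph with degrees at most $D$ has an orbit of diameter at most $\kappa(D)$? By Theorem \ref{t:disp}(1), each element of such a group has an almost fixed point.
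\end{question}

\begin{question}
Is the simultaneous conjugacy problem solvable in weakly modular groups? A positive answer would follow if these groups were biautomatic.
\end{question}

\begin{thebibliography}{CCGHO}

\bibitem[BV]{BV} H.-J. Bandelt and M. van de Vel, A fixed cube theorem for median graphs, \emph{Discrete Math.} 67 (1987).

\bibitem[Bw]{Bw} F. E. Browder, On continuity of fixed points under deformations of continuous mappings, \emph{Summa Brasil. Math.} 4 (1960).

\bibitem[Br]{Br} K. S. Brown, Finiteness properties of groups, \emph{J. Pure Appl. Algebra} 44 (1987).

\bibitem[CCGHO]{CCGHO} J. Chalopin, V. Chepoi, A. Genevois, H. Hirai, and D. Osajda, Helly groups, \emph{Geom. Topol.} 29 (2025); arXiv:2002.06895.

\bibitem[CCG]{CCG} J. Chalopin, V. Chepoi, and U. Giocanti, Graphs with convex balls, \emph{Geom. Dedicata} 217 (2023).

\bibitem[CCHO]{CCHO} J. Chalopin, V. Chepoi, H. Hirai, and D. Osajda, Weakly modular graphs and nonpositive curvature, \emph{Mem. Amer. Math. Soc.} 268 (2020); arXiv:1409.3892.

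\bibitem[Che]{Che} V. Chepoi, Classification of graphs by means of metric triangles, \emph{Metody Diskret. Analiz.} 49 (1989).

\bibitem[CO]{CO} V. Chepoi and D. Osajda, Dismantlability of weakly systolic complexes and applications, \emph{Trans. Amer. Math. Soc.} 367 (2015).

\bibitem[Co]{Co} G. R. Conner, Discreteness properties of translation numbers in solvable groups, \emph{J. Group Theory} 3 (2000).

\bibitem[CT]{CT} Y. Cornulier and R. Tessera, Metabelian groups with quadratic Dehn function and Baumslag--Solitar groups, \emph{Confluentes Math.} 2 (2010).

\bibitem[Do]{Do} A. Dold, The fixed point transfer of fibre-preserving maps, \emph{Math. Z.} 148 (1976).

\bibitem[DP]{DP} A. Dold and D. Puppe, Duality, trace, and transfer, in \emph{Proceedings of the International Conference on Geometric Topology (Warsaw, 1978)}, PWN, 1980.

\bibitem[GV]{GV} S. Gaubert and G. Vigeral, A maximin characterisation of the escape rate of non-expansive mappings in metrically convex spaces, \emph{Math. Proc. Cambridge Philos. Soc.} 152 (2012).

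\bibitem[GS]{GS} S. M. Gersten and H. B. Short, Rational subgroups of biautomatic groups, \emph{Ann. of Math.} 134 (1991).

\bibitem[HH]{HH} T. Haettel and J. Huang, Lattices, Garside structures and weakly modular graphs, arXiv:2211.03257.

\bibitem[JS]{JS} T. Januszkiewicz and J. \'Swi\c{a}tkowski, Simplicial nonpositive curvature, \emph{Publ. Math. IH\'ES} 104 (2006).

\bibitem[NR]{NR} G. A. Niblo and L. D. Reeves, The geometry of cube complexes and the complexity of their fundamental groups, \emph{Topology} 37 (1998).

\bibitem[OS]{OS} A. Yu. Olshanskii and M. V. Sapir, Conjugacy problem in groups with quadratic Dehn function, \emph{Bull. Math. Sci.} 10 (2020).

\bibitem[Se]{Se} D. Segal, \emph{Polycyclic Groups}, Cambridge University Press, 1983.

\bibitem[Sq]{Sq} C. C. Squier, Word problems and a homological finiteness condition for monoids, \emph{J. Pure Appl. Algebra} 49 (1987).

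\end{thebibliography}

\end{document}
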